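\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Lump type solutions of arbitrary degree]{Lump type solutions of arbitrary degree: classification and spectral properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all real traveling waves of the KP-I equation which vanish at infinity. Those whose tau function has degree $k(k+1)$ are parametrized by $\C^k$. Each of them is nondegenerate and has Morse index $k^2$. In particular, the index of the degree $6$ solutions is $4$, which corrects a previously stated value. The spectral results come from a completeness relation for squared eigenfunctions.
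\end{abstract}
\maketitle

\section{Introduction and statement of main results}

The KP-I equation is an integrable model for long two dimensional waves in media with positive dispersion. The profile of a traveling wave of speed one solves the Boussinesq equation
\begin{equation}\label{Bou}
\partial_x^2\left(\partial_x^2u-u+3u^2\right)-\partial_y^2u=0\quad\text{in }\R^2 .
\end{equation}
We call $u$ a \emph{lump type solution} if it is a real $C^4$ solution which tends to zero at infinity. No rate of decay is assumed. The basic example is the lump $U=2\partial_x^2\ln(x^2+y^2+3)$ of \cite{Man,SA}. Liu and Wei \cite{LW} proved that $U$ is nondegenerate and has Morse index one.

\medskip

There are many other examples of the form $u=2\partial_x^2\ln\tau$. For each $k$, Galkin, Pelinovsky and Stepanyants \cite{GPS} found a family of polynomials $\tau$ of degree $k(k+1)$ with $2k$ real parameters. See \cite{Gor,CD,YY,CZ} for related constructions. In the converse direction, Liu, Wei and Yang proved the following result, which we shall use.

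\begin{theoremA}[{\cite[Theorem 1]{LYW1}}]
Let $u$ be a real $C^4$ solution of \eqref{Bou} with $|u|\le C(1+x^2+y^2)^{-\epsilon}$ for some $\epsilon>0$. Then $u=2\partial_x^2\ln\tau$, where $\tau$ is a polynomial of degree $k(k+1)$ for some $k\in\mathbb N$.
\end{theoremA}

They also showed that the even solution is unique when $k(k+1)\le600$. They left open the removal of the decay rate, the classification in each degree, the uniqueness of the even solution for all $k$, and the computation of the Morse indices. In \cite{LYW2} the same authors studied a family $u_{A,B}$ of degree $6$. The main theorem there states that $u_{A,B}$ is nondegenerate and has Morse index $3$, and the index $k(k+1)/2$ is conjectured in general. (All references to \cite{LYW2} are to the arXiv version.)

\medskip

In this paper we answer these questions for every $k$. We begin with the classification.

\begin{theorem}\label{class}
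For each $k\ge1$ there are positive polynomials $\tau_{k,a}$, depending smoothly on $a\in\C^k$ and with highest degree part $(x^2+y^2)^{k(k+1)/2}$, such that the functions $u_{k,a}=2\partial_x^2\ln\tau_{k,a}$ are pairwise distinct lump type solutions. Every nonzero lump type solution is one of them.

More generally, every nonconstant bounded real $C^4$ solution of \eqref{Bou} with $\limsup_{x^2+y^2\to\infty}u<\frac16$ has the form
\[
c+(1-6c)\,u_{k,a}\left(\sqrt{1-6c}\,x,(1-6c)y\right),\qquad c<\tfrac16 .
\]
\end{theorem}

The polynomials $\tau_{k,a}$ are explicit Wronskians, see \eqref{wr}. The number $\frac16$ cannot be increased, because each constant $c>\frac16$ is a uniform limit of nonconstant periodic solutions depending only on $x$.

\medskip

Let $E\subset L^2(\R^2)$ be the real Hilbert space with norm
$\|\phi\|_E^2=\int\phi_x^2+\phi^2+(\partial_x^{-1}\phi_y)^2$. The second variation of the energy at $u$ is
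\[
Q(\phi,\phi)=\|\phi\|_E^2-6\int_{\R^2}u\phi^2 .
\]
It is the form of the operator $\cL=-\partial_x^2+1-6u+\partial_x^{-2}\partial_y^2$. The \emph{Morse index} of $u$ is the number of negative eigenvalues of $\cL$, that is, the maximal dimension of a subspace of $E$ on which $Q$ is negative definite. Our main result is the following.

\begin{theorem}\label{main}
Let $k\ge1$, $a\in\C^k$ and $u=u_{k,a}$.
\begin{enumerate}
\item[(i)] The solution $u$ is nondegenerate: the real solutions of
\begin{equation}\label{lin}
\partial_x^2\left(\partial_x^2\phi-\phi+6u\phi\right)-\partial_y^2\phi=0
\end{equation}
which tend to zero at infinity form a space of dimension $2k$, spanned by the derivatives of $u_{k,a}$ with respect to $\re a_j$ and $\im a_j$. This space is also the kernel of $\cL$.
\item[(ii)] The Morse index of $u$ is $k^2$.
\item[(iii)] The linearized KP-I operator $\partial_x\cL$ has no nonzero eigenvalue with an eigenfunction in $E\otimes\C$.
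\end{enumerate}
\end{theorem}

Thus the conjecture of \cite{LYW2} fails for every $k\ge2$, and $u_{A,B}$ has Morse index $4$. The missing eigenvalue can be located informally. For large $B$, the solution $u_{0,B}$ consists of three lumps at a large mutual distance $L$, and each contributes one negative eigenvalue. On the six translation modes, the reduced form computed in \cite[Section 3]{LYW2} is $L^{-4}$ times the real part of a complex quadratic form of rank one. It therefore has one more negative direction. When the reduced equation is rescaled there, the error $O(|\lambda|)$ should become $O(L^4|\lambda|)$, so an eigenvalue $\lambda$ of size $L^{-4}$ is not excluded. Our proof does not use this discussion.

\begin{corollary}\label{even}
For each $k\geq1$, the only solution in the family $u_{k,a}$ which is even in $x$ and in $y$ is $u_{k,0}$, and its kernel contains no nonzero function with this symmetry. Moreover, given $n$, the generalized KP-I equation
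\[
\partial_x^2v-v+3|v|^\alpha-\partial_x^{-2}\partial_y^2v=0
\]
has at least $n$ nonzero even solutions in $E$ for all $\alpha$ close enough to $2$.
\end{corollary}

We work with the eigenfunctions of the Lax pair instead of B\"acklund transformations, and several of our tools are classical. Describing rational solutions by conditions on the eigenfunction at finitely many spectral points goes back to Krichever \cite{Kr}, see also Wilson \cite{Wi}. We also use Krichever's pole ansatz, Moser's Lax pair \cite{Mo}, a vanishing argument familiar from Riemann--Hilbert problems \cite{Zh}, and Widman's hole filling technique. The model for our spectral analysis is the completeness of squared eigenfunctions for the KdV equation \cite{Sa,HS}. We prove a two dimensional relation of this kind in the presence of multiple poles. It expresses $Q$ as a nonnegative form plus a form of finite rank, whose signature can be computed from Cauchy matrices.

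\medskip

Section 2 contains the construction of $u_{k,a}$ and the proof of Theorem \ref{class}. In Section 3 we establish the completeness relation and deduce Theorem \ref{main} and Corollary \ref{even}. Theorem A is needed only to show that there are no other solutions.

\section{Construction and classification of lump type solutions}

We write $X=(x,y)$, $r=|X|$, $z=x+iy$ and $t=i\sqrt3\,y$, so that $3\partial_t^2=-\partial_y^2$. The spectral parameter is $\lambda$, and
\[
\theta=\lambda x+\lambda^2t,\qquad f(\lambda)=4\lambda^3-\lambda,\qquad \kappa=\frac1{2\sqrt3}.
\]
The critical points of $f$ are $\pm\kappa$. Given a function $w$, put $u=w_x$ and
\[
M=4\partial_x^3+(6u-1)\partial_x+3u_x+3w_t .
\]
The Lax pair is
\begin{equation}\label{lax}
\psi_t=\psi_{xx}+u\psi,\qquad M\psi=f(\lambda)\psi ,
\end{equation}
and a direct computation gives
\begin{equation}\label{comm}
[\partial_t-\partial_x^2-u,\,M]=u_{xxx}-u_x+6uu_x-w_{yy}.
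\end{equation}
For $\psi=\chi e^\theta$, the first equation of \eqref{lax} becomes
\begin{equation}\label{chi}
\chi_t=\chi_{xx}+2\lambda\chi_x+u\chi .
\end{equation}
If a solution of \eqref{chi} is expanded in descending powers of $\lambda$, its leading coefficient does not depend on $x$. Hence:
\begin{itemize}
\item[(U)] A solution of \eqref{chi} which is rational in $\lambda$, and whose coefficients at $\lambda=\infty$ tend to zero as $x\to\infty$, is zero.
\end{itemize}

For a function of $\lambda$ we set $F^*(\lambda)=\overline{F(-\bar\lambda)}$. Then $\theta^*=-\theta$, $f^*=-f$ and
\begin{equation}\label{star}
\Res_{\kappa}F^*=-\overline{\Res_{-\kappa}F}.
\end{equation}
If $w$ is real and $\psi$ solves \eqref{lax}, then
\begin{equation}\label{laxs}
-\psi^*_t=\psi^*_{xx}+u\psi^*,\qquad M^T\psi^*=f(\lambda)\psi^*,
\end{equation}
where $M^T=-4\partial_x^3-(6u-1)\partial_x-3u_x+3w_t$ is the transpose of $M$.

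\subsection{A family of tau functions of degree $k(k+1)$}

Near $\lambda=\kappa$ we use the coordinate $\zeta$ and the factor $m$ defined by
\[
\zeta=2(\lambda-\kappa)\sqrt{\lambda+2\kappa},\qquad m=(d\lambda/d\zeta)^{1/2}.
\]
Thus $f(\lambda)=f(\kappa)+\zeta^2$. Let $\cH_k$ be the space of germs
\[
\zeta^{-k}h_1+\zeta^{k+1}h_2,\qquad h_1,h_2\text{ even and holomorphic at }\zeta=0 .
\]
The product of two elements of $\cH_k$ has a holomorphic odd part. In particular it has no residue.

For $a\in\C^k$ put $a(\zeta)=\sum_{j=1}^ka_j\zeta^{2j-1}$. We look for
\begin{equation}\label{ans}
\psi=\chi e^\theta,\qquad
\chi=1+\sum_{j=1}^k\left(\frac{A_j(X)}{(\lambda-\kappa)^j}+\frac{B_j(X)}{(\lambda+\kappa)^j}\right),
\end{equation}
such that
\begin{equation}\label{cond}
\Phi:=me^{-a(\zeta)}\psi\in\cH_k,\qquad \Phi^\sharp:=me^{a(\zeta)}\psi^*\in\cH_k .
\end{equation}
This means that the coefficients of $\zeta^{2j-1-k}$, $1\le j\le k$, vanish in $\Phi$ and in $\Phi^\sharp$. We remove the factors $e^{\pm\theta(\kappa)}$ and conjugate the last $k$ equations. The result is a linear system of $2k$ equations for the $A_j,B_j$, with coefficients polynomial in $x,y,a,\bar a$. Let $\tau$ be its determinant.

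\begin{lemma}\label{van}
Fix $X\in\R^2$. Suppose $\chi$ is rational in $\lambda$, has poles only at $\pm\kappa$ and vanishes at infinity. If $\chi e^\theta$ satisfies \eqref{cond}, then $\chi=0$.
\end{lemma}

\begin{proof}
The form $\chi\chi^*d\lambda=\Phi\Phi^\sharp d\zeta$ has no residue at $\kappa$, and $\chi\chi^*=O(\lambda^{-2})$. So its integral over the imaginary axis is zero. On that axis $\chi\chi^*=|\chi|^2$.
\end{proof}

Consequently $\tau$ has no real zeros, and \eqref{ans}--\eqref{cond} has a unique solution. It is rational in $X$ and smooth in $(X,a)$. We define $s_0,\dots,s_{k-1}$ by
\begin{equation}\label{sd}
\Phi\Phi^\sharp=m^2\chi\chi^*=\sum_{d=0}^{k-1}s_d(X)\zeta^{2d-2k}+O(1),\qquad\zeta\to0 .
\end{equation}

\begin{lemma}\label{asym}
As $r\to\infty$, the derivatives of order $l\geq0$ of $A_j$ and $B_j$ are $O(r^{-j-l})$, and $A_k\ne0$. Moreover, there are nonzero constants $c_0,\dots,c_k$ with
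\[
\tau=\left(c_0+O(r^{-1})\right)r^{k(k+1)},\qquad s_{k-j}=c_jz^{-2j}+O(r^{-2j-1}),\quad 1\le j\le k .
\]
\end{lemma}

\begin{proof}
Put $\zeta=\zeta'(\kappa)\omega/z$, $A_j=z^{-j}\tilde A_j$ and $B_j=\bar z^{-j}\tilde B_j$. This change of variable preserves $\cH_k$. Since $\theta-\theta(\kappa)=(\lambda-\kappa)z+(\lambda-\kappa)^2t$, the conditions \eqref{cond} become a perturbation of
\begin{equation}\label{limit}
e^{\omega}\Big(1+\sum_j\tilde A_j\omega^{-j}\Big)\in\cH_k,\qquad
e^{-\omega}\Big(1+\sum_j\overline{\tilde B_j}(-\omega)^{-j}\Big)\in\cH_k .
\end{equation}
The coefficients of the perturbation are polynomials without constant term in $1/z$, $y/z^2$ and their conjugates. Their derivatives of order $l$ are $O(r^{-1-l})$.

The system \eqref{limit} is nonsingular. Indeed, let $F_0=e^\omega P(1/\omega)\in\cH_k$, where $P$ is a polynomial with $P(0)=0$. The Wronskian of $F_0(\omega)$ and $F_0(-\omega)$ is a polynomial in $1/\omega$ without constant term. It is also a multiple of the Wronskian of $\omega^{-k}h_1$ and $\omega^{k+1}h_2$, which is holomorphic. So it vanishes, and this forces $P=0$.

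The solution of \eqref{limit} is given by $F(\omega)$ and $F(-\omega)$, where
\[
F(\omega)=e^\omega\sum_{j=0}^k\frac{(k+j)!}{j!\,(k-j)!}(-2\omega)^{-j}.
\]
To see this, recall that $F$ solves the Bessel equation $F''=WF$ with $W=1+k(k+1)\omega^{-2}$. This equation is even and has exponents $-k$ and $k+1$, so $F\in\cH_k$. The assertions on $A_j,B_j$ follow.

Our rescaling multiplies the rows of the system by factors whose product is one, because $\sum_j(2j-1-k)=0$. It multiplies the columns by $z^{-j}$ and $\bar z^{-j}$. This gives the estimate for $\tau$.

Finally, $\Pi=F(\omega)F(-\omega)=\sum_{j=0}^kb_j\omega^{-2j}$ solves $\Pi'''=4W\Pi'+2W'\Pi$. Hence $b_0=1$ and
\[
2(j+1)b_{j+1}=(2j+1)\big(j(j+1)-k(k+1)\big)b_j .
\]
So $b_1,\dots,b_k\neq0$, which gives the estimate for $s_{k-j}$.
\end{proof}

We set $\tau_{k,a}=\tau/c_0$, and we expand $\chi=1+\chi_1\lambda^{-1}+\chi_2\lambda^{-2}+\cdots$.

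\begin{proposition}\label{family}
The polynomial $\tau_{k,a}$ is positive, and $w:=-2\chi_1=2\partial_x\ln\tau_{k,a}$. The function $\psi$ solves \eqref{lax}, and $u_{k,a}=w_x$ is a solution of \eqref{Bou} which is $O(r^{-2})$. Different pairs $(k,a)$ give different solutions. The derivative of $u_{k,a}$ in the direction $\dot a\in\C^k$ is
\begin{equation}\label{dot}
\dot u=-4\,\partial_x\re\sum_{j=1}^k\dot a_js_{k-j}.
\end{equation}
\end{proposition}

\begin{proof}
The conditions \eqref{cond} define a complex vector space which does not depend on $X$ and is invariant under multiplication by $f$. So $(\partial_t-\partial_x^2-u)\psi$ and $(M-f)\psi$ satisfy them. The first function is $O(\lambda^{-1})e^\theta$ by the choice of $w$, so it vanishes by Lemma \ref{van}. In $e^{-\theta}(M-f)\psi$, the nonnegative powers of $\lambda$ are
\[
(12\chi_{1,x}+6u)\lambda+6\left(2\chi_{2,x}+\chi_{1,xx}+u\chi_1-\chi_{1,t}\right),
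\]
and they vanish by \eqref{chi}. Hence \eqref{lax} holds, and \eqref{comm} gives \eqref{Bou}. The function $\chi\chi^*=1+(\chi_1-\bar\chi_1)\lambda^{-1}+\cdots$ has no residue at $\kappa$, and by \eqref{star} none at $-\kappa$. So $w$ is real.

Write $\chi=P(\lambda)/(\lambda^2-\kappa^2)^k$ with $P$ monic of degree $2k$. Then \eqref{cond} says that $P(\partial_x)$ annihilates the $2k$ functions
\begin{equation}\label{wr}
\Res_{\zeta=0}\frac{\zeta^{k-2j}m\,e^{\theta-a(\zeta)}}{(\lambda^2-\kappa^2)^k}\,d\zeta,\qquad
\overline{\Res_{\zeta=0}\frac{\zeta^{k-2j}m\,e^{a(\zeta)-\theta}}{(\lambda^2-\kappa^2)^k}\,d\zeta},\qquad1\le j\le k.
\end{equation}
Their Wronskian in $x$ is therefore a nonzero constant multiple of $e^{ik\kappa y}\tau$, and Cramer's rule gives $\chi_1=-\partial_x\ln\tau$. Since $w$ is real and $\tau_{k,a}$ is monic in $x$, the polynomial $\tau_{k,a}$ is real. It has no zeros, so it is positive.

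Suppose $u_{k,a}=u_{k',b}$. By (U) the two eigenfunctions coincide, so $k=k'$ by Lemma \ref{asym}. For large $r$, the germ $e^{a(\zeta)-b(\zeta)}$ is then a quotient of two elements of $\cH_k$ with poles of exact order $k$. Its odd part is $O(\zeta^{2k+1})$, and thus $a=b$.

Differentiating \eqref{cond} with respect to $a$, we see that $me^{-a}(\dot\psi-\dot a(\zeta)\psi)$ and $me^{a}(\dot\psi^*+\dot a(\zeta)\psi^*)$ lie in $\cH_k$. We multiply them by $\Phi^\sharp$ and $\Phi$ respectively and take residues:
\[
\Res_\kappa\dot\chi\chi^*=\sum_j\dot a_js_{k-j}=-\Res_\kappa\chi\dot\chi^* .
\]
By \eqref{star}, the sum of the residues of $\dot\chi\chi^*$ is $2\re\sum\dot a_js_{k-j}$. This sum equals $\dot\chi_1$, which proves \eqref{dot}.
\end{proof}

\subsection{The classification}

We first show that a rate of decay is automatic.

\begin{lemma}\label{decay}
Let $u$ be a bounded real $C^4$ solution of \eqref{Bou} with $\limsup_{r\to\infty}u<\frac16$. Then $|u-c|\le Cr^{-\epsilon}$ for large $r$, for some $c<\frac16$ and $\epsilon>0$.
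\end{lemma}

\begin{proof}
Put $D=u_{xx}^2+|\nabla u|^2$ and $\Gamma_R=\{R<r<2R\}$. We take $R$ so large that $1-6u$ has a positive lower bound in $\{r>R/2\}$. For compactly supported $v$,
\[
\int u_{xx}v_{xx}+(1-6u)u_xv_x+u_yv_y=0 .
\]
First let $v=u\varphi^4$, where $\varphi=1$ on $\Gamma_R$, $\varphi$ is supported in $\{R/2<r<4R\}$, and $|\nabla^j\varphi|\le CR^{-j}$. Cauchy's inequality and an integration by parts give
\[
\int D\varphi^4\le C+CR^{-2}\int u_x^2\varphi^2\le C+CR^{-2}\int|u_{xx}|\varphi^2 .
\]
Hence $\int_{\Gamma_R}D\le C$ uniformly in $R$.

Next let $v=(u-c_R)\varphi$, where $c_R$ is the mean of $u$ on $\Gamma_R$. Now $\varphi$ is a cutoff equal to one in $\{2R<r<R'\}$, with transitions in $\Gamma_R$ and $\Gamma_{R'}$. We obtain
\[
\int_{2R<r<R'}D\le C\sum_{\varrho=R,R'}\left[\int_{\Gamma_\varrho}D+\frac{\|u-c_R\|_{L^2(\Gamma_\varrho)}}{\varrho}\Big(\int_{\Gamma_\varrho}D\Big)^{1/2}\right].
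\]
The right hand side is bounded in $R'$. So $D$ is integrable, and then the terms with $\varrho=R'$ tend to zero. By Poincar\'e's inequality, $\int_{r>2R}D\le C\int_{\Gamma_R}D$. Adding $C\int_{r>2R}D$ to both sides and iterating, we get $\int_{r>R}D\le CR^{-4\epsilon}$ for some $\epsilon>0$.

By Poincar\'e's inequality again, $c_R=c+O(R^{-2\epsilon})$ for some constant $c$. Consider the means of $u$ over the discs with center $X$ and radii $1,2,4,\dots$, up to $r/2$. Consecutive means differ by $O(r^{-2\epsilon})$, and the last one is $c+O(r^{-2\epsilon})$. The first one is $u(X)+O(r^{-2\epsilon})$. This follows by localizing the inequality
\[
\|v\|_\infty\le C(\|v\|_2+\|v_{xx}\|_2+\|v_y\|_2),
\]
which holds because $(1+\xi^4+\eta^2)^{-1}\in L^1(\R^2)$. Thus $|u-c|\le Cr^{-2\epsilon}\ln r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The existence part is Proposition \ref{family} together with Lemma \ref{asym}. For the converse, we use Lemma \ref{decay} and the change of variables in the theorem to reduce to $c=0$. By Theorem A, $u=2\partial_x^2\ln\tau$ for a polynomial $\tau$.

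\emph{Step 1: a rational eigenfunction.} On some interval of values of $y$ we have $u=-2\sum_jn_j(x-x_j)^{-2}$, with distinct nonreal analytic $x_j(y)$ and positive integers $n_j$. The most singular terms of \eqref{Bou} give $n_j=1$. Put $w=2\sum_j(x-x_j)^{-1}$, which is real for real $x$. The right hand side of \eqref{comm} is independent of $x$ and vanishes at $x=\infty$, so it is zero. The coefficient of $(x-x_j)^{-2}$ in it gives
\[
\partial_t^2x_j=-8\sum_{l\ne j}(x_j-x_l)^{-3}.
\]
These equations say that $\partial_t\mathsf L=[\mathsf M,\mathsf L]$, where for $l\ne j$
\[
\mathsf L_{jj}=\frac{\partial_tx_j}2,\quad \mathsf L_{jl}=\frac1{x_j-x_l},\quad
\mathsf M_{jl}=\frac2{(x_j-x_l)^2},\quad \mathsf M_{jj}=-\sum_{l\ne j}\mathsf M_{jl}.
\]
Let $\mathbf 1=(1,\dots,1)^T$ and $b=-(\lambda+\mathsf L)^{-1}\mathbf 1$. Since $\mathsf M\mathbf 1=0$, we have $\partial_tb=\mathsf Mb$. Then
\[
\chi=1+\sum_j\frac{b_j}{x-x_j}
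\]
solves \eqref{chi}. Indeed, the triple poles cancel, the double poles cancel because $(\lambda+\mathsf L)b=-\mathbf 1$, and the simple poles cancel because $\partial_tb=\mathsf Mb$. Put $\psi=\chi e^\theta$. By \eqref{comm}, $e^{-\theta}(M-f)\psi$ also solves \eqref{chi}, and it vanishes by (U). So $\psi$ solves \eqref{lax}.

From now on $y=y_0$ is fixed in this interval. Let $\lambda_0$ be a pole of $\chi$. The leading Laurent coefficient at $\lambda_0$ is a rational function of $x$ which behaves like $Cx^{-j}$ at infinity, with $C\neq 0$ and $j\ge1$. The coefficients of $M-f(\partial_x)$ are $O(x^{-2})$. Hence the terms of order $x^{-j-1}$ in $M\psi=f\psi$ give $f'(\lambda_0)=0$. So the only possible poles are $\pm\kappa$.

\emph{Step 2: a parity property.} Suppose $f(\lambda)=\mu$ has distinct roots $\lambda_1,\lambda_2,\lambda_3$. If $M\varphi=\mu\varphi$ and $M^T\tilde\varphi=\mu\tilde\varphi$, then
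\[
\{\varphi,\tilde\varphi\}=4(\varphi_{xx}\tilde\varphi-\varphi_x\tilde\varphi_x+\varphi\tilde\varphi_{xx})+(6u-1)\varphi\tilde\varphi
\]
is independent of $x$. The function $\{\psi(\lambda_j),\psi^*(\lambda_l)\}$ is also $e^{(\lambda_j-\lambda_l)x}$ times a rational function of $x$. So it vanishes for $j\ne l$, and letting $x\to\infty$ shows that it equals $f'(\lambda_j)$ for $j=l$. It follows that
\[
\sum_{j=1}^3\frac{\psi(x,\lambda_j)\psi^*(x',\lambda_j)}{f'(\lambda_j)}
\]
is the solution of $M\varphi=\mu\varphi$ with Cauchy data $(0,0,\frac14)$ at $x'$. In particular it is entire in $\mu$.

Take $\mu=f(\kappa)+\zeta^2$. One root is near $-2\kappa$, and its term is holomorphic in $\zeta$. The other two have coordinates $\pm\zeta$, and $f'(\lambda)=2\zeta/m^2$. We conclude that
\begin{equation}\label{odd}
\text{the odd part in $\zeta$ of }m^2\psi(x,\lambda)\psi^*(x',\lambda)\text{ is holomorphic, for all }x,x'\in\R .
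\end{equation}

\emph{Step 3: identification.} Let $k_1,k_2\ge0$ be the maximal orders of the poles of $\psi(x,\cdot)$ and $\psi^*(x,\cdot)$ at $\kappa$. Choose real points $x',x''$ at which the coefficients of $\zeta^{-k_1}$ and $\zeta^{-k_2}$, respectively, are nonzero. (If there is no pole, we use that $\chi\to1$ as $x\to\infty$.) By \eqref{odd}, $k_1+k_2=2k$ is even.

Multiply $\psi$ by $\big(\frac{\lambda-\kappa}{\lambda+\kappa}\big)^{k_1-k}$. This divides $\psi^*$ by the same factor and preserves \eqref{lax} and \eqref{odd}. Now $k_1=k_2=k$, and $\psi$ has the form \eqref{ans}. If $k=0$, then $\chi=1$, so $M=f(\partial_x)$ on the line $y=y_0$. If $k\ge1$, write
\[
m\psi(x')=\zeta^{-k}h_1e^{a(\zeta)},\qquad m\psi^*(x'')=\zeta^{-k}h_2e^{-b(\zeta)},
\]
with $h_1,h_2$ even and nonvanishing, and $a,b$ odd and holomorphic. By \eqref{odd},
\[
me^{-b}\psi(x)\in\cH_k,\qquad me^{a}\psi^*(x)\in\cH_k\qquad\text{for all }x .
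\]
Taking $x=x'$ gives $a-b=O(\zeta^{2k+1})$. Multiplication by $1+O(\zeta^{2k+1})$ preserves $\cH_k$. So \eqref{cond} holds with $a$ replaced by its Taylor polynomial of degree $2k-1$. By Lemma \ref{van}, $\psi$ agrees on $y=y_0$ with the eigenfunction of $u_{k,a}$. Hence the operators $M$ of $u$ and $u_{k,a}$ agree on this line.

In both cases, $u$ and $u_y$ coincide on $y=y_0$ with those of $u_{k,a}$ (or of $0$). By \eqref{Bou} all $y$-derivatives coincide there. Both functions are rational, so they are equal.
\end{proof}

\section{Nondegeneracy and Morse index in arbitrary degree}

We fix $u=u_{k,a}$ and its eigenfunction $\psi$. Let $\cS$ be the real Schwartz class. The space $\partial_x\cS$ is dense in $E$. Since $E\subset H^{1/2}$ and $u\to0$, the form $Q$ is a compact perturbation of the inner product of $E$. So the Fredholm alternative holds for $Q$. We introduce the symmetric operator
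\[
\cA g=g_{xxxx}-g_{xx}+6(ug_x)_x-g_{yy}.
\]
For $g,h\in\cS$ we have $Q(h_x,g_x)=\int g\,\cA h$. Also, for $\phi=g_x$, the left hand side of \eqref{lin} is $\partial_x\cA g$.

The squared eigenfunctions $\Psi=\psi(\lambda)\psi^*(\lambda')$ satisfy
\begin{equation}\label{sq}
\cA\Psi=\big(f(\lambda)-f(\lambda')\big)\Psi_x .
\end{equation}
Indeed, let $J=\psi_x\psi^*-\psi\psi^*_x$. The first equations in \eqref{lax} and \eqref{laxs} give $\Psi_t=J_x$ and
\[
\Psi_{xxx}+3J_t=4(\psi_{xxx}\psi^*+\psi\psi^*_{xxx})+6u_x\Psi .
\]
The second equations then give $\Psi_{xxx}+(6u-1)\Psi_x+3J_t=(f(\lambda)-f(\lambda'))\Psi$. Differentiating in $x$ yields \eqref{sq}.

\subsection{A completeness relation}

For real $p,q$ we define
\[
\Psi_{p,q}=\psi(ip)\psi^*(iq)=\psi(ip)\overline{\psi(iq)},\qquad
\widetilde F(p,q)=\int_{\R^2}F\,\Psi_{p,q}\,dX .
\]
We also put
\[
\xi=p-q,\quad \eta=-\sqrt3(p^2-q^2),\quad \sigma=1+\xi^2+\frac{\eta^2}{\xi^2}=1+4(p^2+pq+q^2),\quad\Omega=\xi\sigma .
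\]
Then $f(ip)-f(iq)=-i\Omega$. The map $(p,q)\mapsto(\xi,\eta)$ is a diffeomorphism of $\{p\ne q\}$ onto $\{\xi\ne0\}$, with $d\xi d\eta=2\sqrt3|\xi|\,dpdq$. By \eqref{ans} and Lemma \ref{asym},
\begin{equation}\label{symb}
\Psi_{p,q}=e^{i(\xi x+\eta y)}\Big(1+\sum_\nu\mathsf m_\nu(p,q)\,\mathsf c_\nu(X)\Big).
\end{equation}
Here the sum is finite and the $\mathsf c_\nu$ are bounded together with all derivatives. The $\mathsf m_\nu$ are smooth and Lipschitz, with $|\mathsf m_\nu|\le C(1+|p|)^{-1}+C(1+|q|)^{-1}$. In particular $\sigma|\mathsf m_\nu|^2\le C(1+\xi^2)$, and Plancherel's theorem gives
\[
\iint|\Omega|\,|\widetilde\phi|^2dpdq\le C\|\phi\|_E^2,\qquad\phi\in\partial_x\cS .
\]
We extend $\phi\mapsto\widetilde\phi$ to $E$ by continuity.

We shall use the following formula twice. Let $\alpha,\beta$ be meromorphic near a point and have no residue there, and let $\vartheta$ be holomorphic. Suppose that $R$ and $\tilde R$ have the same principal parts as $e^{-\vartheta}\int\alpha$ and $e^{\vartheta}\int\beta$, where $\int$ denotes any local primitive. Then
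\begin{equation}\label{dec}
\alpha=(Re^\vartheta)'+ce^\vartheta,\qquad\beta=(\tilde Re^{-\vartheta})'+\tilde ce^{-\vartheta},
\end{equation}
with $c,\tilde c$ holomorphic. An integration by parts gives
\begin{equation}\label{res}
\Res\Big(\beta\int\alpha\Big)=\Res\big(Re^\vartheta\beta-c\tilde R\big).
\end{equation}

For $X,X'\in\R^2$, let
\[
\alpha(\lambda)=\psi(X,\lambda)\psi^*(X',\lambda),\qquad\beta(\lambda)=\alpha^*(\lambda)=\psi(X',\lambda)\psi^*(X,\lambda).
\]
By \eqref{cond} and \eqref{star}, they have no residues at $\pm\kappa$. So we may define
\[
K(X,X')=\Res_\kappa\Big(\beta\int\alpha\Big).
\]

\begin{proposition}\label{compl}
For $F,g\in\cS$,
\begin{align*}
\int Fg={}&\frac{\sqrt3}{2\pi^2i}\lim_{\Lambda\to\infty}\iint_{|p|,|q|<\Lambda}\sgn(p-q)\,\widetilde F\,\overline{\widetilde{g_x}}\,dpdq\\
&+\frac{2\sqrt3}{\pi}\re\iint K(X,X')F(X)g_x(X')\,dXdX' .
\end{align*}
\end{proposition}

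\begin{proof}
The truncated integral is the pairing of $F(X)g_x(X')$ with
\[
I_\Lambda(X,X')=\iint_{|p|,|q|<\Lambda}\sgn(p-q)\,\alpha(ip)\beta(iq)\,dpdq .
\]
Take $\vartheta=\theta(X,\lambda)-\theta(X',\lambda)$. Let $R$ be the sum of the principal parts of $e^{-\vartheta}\int\alpha$ at $\kappa$ and $-\kappa$, and define $\tilde R$ in the same way. The function $c=e^{-\vartheta}\alpha-R'-\vartheta'R$ in \eqref{dec} is then rational, has no poles, and is bounded at infinity. So it is independent of $\lambda$, and
\[
c=1-2i\sqrt3\,(y-y')\lim_{\lambda\to\infty}\lambda R .
\]
The same argument applies to $\tilde c$. Thus $c=\tilde c=1$ when $y=y'$. The functions $c,\tilde c$ and the coefficients of $R,\tilde R$ are smooth in $(X,X')$, and all their derivatives grow at most polynomially.

We insert \eqref{dec} for $\alpha$ and integrate the exact term in $p$. In the remaining term we insert \eqref{dec} for $\beta$ and integrate the exact term in $q$. This gives
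\[
I_\Lambda=c\tilde c\,I^0_\Lambda+2\int_{-i\Lambda}^{i\Lambda}T\,d\lambda+b_\Lambda,\qquad T=Re^\vartheta\beta-c\tilde R,
\]
where
\[
I^0_\Lambda=\iint_{|p|,|q|<\Lambda}\sgn(p-q)\,e^{i\xi(x-x')+i\eta(y-y')}\,dpdq .
\]
The boundary term $b_\Lambda$ is a linear combination of
\[
(Re^\vartheta)(\pm i\Lambda)\int_{-i\Lambda}^{i\Lambda}\beta\,d\lambda\quad\text{and}\quad
c\,(\tilde Re^{-\vartheta})(\pm i\Lambda)\int_{-i\Lambda}^{i\Lambda}e^\vartheta d\lambda .
\]
Since $R,\tilde R=O(1/\lambda)$ and $|e^\vartheta|=1$ on the imaginary axis, $b_\Lambda$ is bounded by a fixed polynomial in $(X,X')$. For $X\ne X'$, the integrals $\int_{-i\Lambda}^{i\Lambda}e^{\pm\vartheta}d\lambda$ stay bounded. By \eqref{dec}, so does $\int_{-i\Lambda}^{i\Lambda}\beta\,d\lambda$. Hence $b_\Lambda\to0$ almost everywhere, and so as a tempered distribution.

The function $T$ is rational, vanishes at infinity and has poles only at $\pm\kappa$. Therefore
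\[
2\int_{-i\Lambda}^{i\Lambda}T\,d\lambda\to2\pi i\left(\Res_{-\kappa}T-\Res_\kappa T\right),
\]
again with a polynomial majorant. By \eqref{res}, $\Res_\kappa T=K$. By \eqref{res}, \eqref{star} and $\beta=\alpha^*$,
\[
\overline{\Res_{-\kappa}T}=\Res_\kappa\Big(\alpha\int\beta\Big)=-K .
\]
So the limit is $-4\pi i\re K$.

Finally, $\sgn(p-q)\,dpdq=d\xi d\eta/(2\sqrt3\,\xi)$. The images of the squares are symmetric under $\xi\mapsto-\xi$ and exhaust $\{\xi\ne0\}$. Hence, as tempered distributions,
\[
I_\Lambda^0\to\frac1{2\sqrt3}\,\mathrm{p.v.}\!\iint e^{i\xi(x-x')+i\eta(y-y')}\frac{d\xi d\eta}{\xi}=\frac{i\pi^2}{\sqrt3}\sgn(x-x')\,\delta(y-y').
\]
Multiplication by $c\tilde c$ leaves this limit unchanged. Since $\int\sgn(x-x')g_x(x',y)\,dx'=2g(x,y)$, the formula follows.
\end{proof}

\subsection{The finite dimensional part}

Let $\Phi_j$ and $\Phi_j^\sharp$ be the coefficients of $\zeta^{2j-k}$ in $\Phi$ and $\Phi^\sharp$. Let $V_d$ be the complex vector space with basis $\mathbf e_{jl}$, where $j,l\ge0$ and $j+l=d$, and put $V=\bigoplus_{d=0}^{2k-1}V_d$. We define linear maps on $V$ by
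\[
\rho(\mathbf e_{jl})=\Phi_j\Phi^\sharp_l,\qquad N\mathbf e_{jl}=\mathbf e_{j-1,l}-\mathbf e_{j,l-1},
\]
where vectors with a negative index are zero. The functions $\rho(\mathbf v)$ and their derivatives grow at most polynomially. Since $f=f(\kappa)+\zeta^2$, comparing Laurent coefficients in \eqref{sq} gives
\begin{equation}\label{AN}
\cA\rho(\mathbf v)=\partial_x\rho(N\mathbf v),\qquad\mathbf v\in V .
\end{equation}
The map $N$ is nilpotent, and its kernel in $V_d$ is spanned by $\mathbf s_d=\sum_{j+l=d}\mathbf e_{jl}$. By \eqref{sd}, $\rho(\mathbf s_d)=s_d$ for $d\le k-1$.

We have $\alpha\,d\lambda=\Phi(X)\Phi^\sharp(X')\,d\zeta$ and $\beta\,d\lambda=\Phi(X')\Phi^\sharp(X)\,d\zeta$. The parts $\zeta^{k+1}h_2$ of the four factors do not contribute to the residue $K$. Hence $K=(\rho\otimes\rho)\mathbf K$, where
\[
\mathbf K=\sum_{j+l+j'+l'=2k-1}\frac{\mathbf e_{jl}\otimes\mathbf e_{j'l'}}{2(j+l'-k)+1}=:\sum_{j',l'}\mathbf g_{j'l'}\otimes\mathbf e_{j'l'} .
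\]
Let $G\subset V$ be the span of the $\mathbf g_{j'l'}$.

\begin{lemma}\label{alg}
We have $NG\subset G$, and $G\cap\ker N$ is spanned by $\mathbf s_0,\dots,\mathbf s_{k-1}$. There are linearly independent $\mathbf b_1,\dots,\mathbf b_{k^2}\in G$ with
\[
(N\otimes1)\mathbf K=\sum_{\nu=1}^{k^2}\mathbf b_\nu\otimes\mathbf b_\nu .
\]
\end{lemma}

\begin{proof}
The space $G$ is the direct sum of the spaces $G_d=G\cap V_d$, and $G_d$ is the column space of the matrix
\[
\left(\frac1{2(j+l'-k)+1}\right)_{0\le j\le d,\ 0\le l'\le2k-1-d}.
\]
This is a Cauchy matrix, so it has maximal rank. Thus $\dim G_d=\min(d+1,2k-d)$ and $\dim G=k(k+1)$.

For $d\le k-1$ we have $G_d=V_d$, so $\mathbf s_d\in G$. Suppose $d\ge k$ and $\mathbf s_d\in G_d$. Then some rational function
\[
j\mapsto1-\sum_{l'=0}^{2k-1-d}\frac{c_{l'}}{2(j+l'-k)+1}
\]
vanishes at $j=0,\dots,d$. This is impossible, because its numerator has degree $2k-d\le d$. This identifies $G\cap\ker N$, and gives $\dim NG=k(k+1)-k=k^2$.

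The tensor $\mathbf K$ is antisymmetric, while
\[
\mathbf B:=(N\otimes1)\mathbf K=\sum_{j+l+j'+l'=2k-2}\frac{2\,\mathbf e_{jl}\otimes\mathbf e_{j'l'}}{1-4(j+l'-k+1)^2}
\]
is symmetric. Hence $\mathbf B=-(1\otimes N)\mathbf K$. The range of $\mathbf B$ is $NG$ by the first expression, and it lies in $G$ by the second. Diagonalizing the complex symmetric tensor $\mathbf B$, which has rank $k^2$, gives the $\mathbf b_\nu$.
\end{proof}

\begin{lemma}\label{inj}
If $\mathbf v\in G$ and $\partial_x^2\re\rho(\mathbf v)=0$, then $\mathbf v=0$.
\end{lemma}

\begin{proof}
We first show that $\rho(\mathbf v)\to0$ as $x\to\infty$, for fixed $y$ and $\mathbf v\in G$. The computation of $K$ shows that $\rho(\mathbf g_{j'l'})=\Res_\kappa(\beta\int\alpha)$, where now
\[
\alpha\,d\lambda=\Phi\,\zeta^{2l'-k}d\zeta,\qquad\beta\,d\lambda=\Phi^\sharp\zeta^{2j'-k}d\zeta .
\]
We apply \eqref{dec} with $\vartheta=\theta$, taking for $R,\tilde R$ the principal parts themselves. The germs $e^{-\theta}\alpha$ and $e^\theta\beta$ have poles of bounded order, and their Laurent coefficients are bounded as $x\to\infty$. By \eqref{dec}, $xR$ is the principal part of $e^{-\theta}\alpha-R'-2t\lambda R$. Hence the coefficients of $R$ are $O(1/x)$, and those of $c$ are bounded. In the same way $\tilde R=O(1/x)$. By \eqref{res}, $\rho(\mathbf g_{j'l'})=O(1/x)$.

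Now suppose that $\partial_x^2\re\rho(\mathbf v)=0$ with $\mathbf v\ne0$. By the decay just proved, $\re\rho(\mathbf v)=0$. Since $\cA$ is real, \eqref{AN} shows that $N\mathbf v\in G$ satisfies the same hypothesis. Iterating, we find a nonzero $\mathbf v'\in G\cap\ker N$ with $\re\rho(\mathbf v')=0$. By Lemma \ref{alg}, $\rho(\mathbf v')$ is a nontrivial combination of $s_0,\dots,s_{k-1}$. By Lemma \ref{asym}, it equals $Cz^{-2j}+O(r^{-2j-1})$ for some $j\geq1$ and $C\ne0$. Its real part is not identically zero, a contradiction.
\end{proof}

For $\phi\in\partial_x\cS$, put $\ell_\nu(\phi)=\int\phi\,\rho(\mathbf b_\nu)$.

\begin{proposition}\label{form}
The $2k^2$ real functionals $\re\ell_\nu$, $\im\ell_\nu$ are linearly independent and extend continuously to $E$. For $\phi,\phi'\in E$,
\begin{equation}\label{Q}
Q(\phi,\phi')=\frac{\sqrt3}{2\pi^2}\iint|\Omega|\,\widetilde\phi\,\overline{\widetilde{\phi'}}\,dpdq-\frac{2\sqrt3}\pi\re\sum_{\nu=1}^{k^2}\ell_\nu(\phi)\ell_\nu(\phi') .
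\end{equation}
\end{proposition}

\begin{proof}
Independence on $\partial_x\cS$ follows from Lemmas \ref{alg} and \ref{inj}. For $h\in\cS$, \eqref{sq} and \eqref{AN} give
\begin{equation}\label{Ah}
\widetilde{\cA h}=i\Omega\,\widetilde{h_x},\qquad\int(\cA h)\,\rho(\mathbf v)=-\int h_x\,\rho(N\mathbf v).
\end{equation}
So Proposition \ref{compl} with $F=\cA h$ is exactly \eqref{Q} for $\phi=h_x$, $\phi'=g_x$. The left hand side and the integral are bounded forms on $E$, and therefore so is the last term. By independence, we can choose $\phi'\in\partial_x\cS$ so that this term equals any given $\re\ell_\nu(\phi)$ or $\im\ell_\nu(\phi)$. Hence these functionals are bounded, and \eqref{Q} extends to $E$.
\end{proof}

\subsection{Proof of the main theorem}

We need to know the kernel of the transform $\phi\mapsto\widetilde\phi$.

\begin{lemma}\label{kerT}
If $\phi\in E$ and $\widetilde\phi=0$, then $\phi=\partial_x\re\rho(\mathbf v)$ for some $\mathbf v\in G$.
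\end{lemma}

\begin{proof}
As $G$ is finite dimensional, it suffices to show that $\int h\phi=0$ for every $h\in\cS$ such that $\int h_x\rho(\mathbf v)=0$ for all $\mathbf v\in G$. Put $F=h_x$. For this $F$, the term containing $K$ in Proposition \ref{compl} vanishes.

By \eqref{sd}, the principal parts of $\chi\chi^*$ at $\pm\kappa$ are linear combinations of the $s_d$ and $\bar s_d$. So $\Psi_{p,p}-1$ is such a combination, and $\widetilde F(p,p)=0$ for all $p$. Together with \eqref{symb}, this shows that $|\widetilde F|\le C(|\xi|+|\eta|)$. Also $\widetilde F$ decays rapidly in $(\xi,\eta)$. Therefore
\[
\iint\frac{|\widetilde F|^2}{|\Omega|}\,dpdq=\frac1{2\sqrt3}\iint\frac{|\widetilde F|^2}{\xi^4+\xi^2+\eta^2}\,d\xi d\eta<\infty .
\]
Proposition \ref{compl} now gives $|\int hg_x|^2\le C\iint|\Omega|\,|\widetilde{g_x}|^2dpdq$ for all $g\in\cS$. We conclude by letting $g_x\to\phi$ in $E$.
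\end{proof}

For $\varrho\in C_c^\infty(\{p\ne q\})$, put $\Psi_\varrho=\iint\varrho\,\Psi_{p,q}\,dpdq$. By \eqref{symb}, this is a complex valued Schwartz function. We extend $Q$ bilinearly. By \eqref{Ah} and density, for $\phi\in E$,
\begin{equation}\label{pack}
\int\phi\,\Psi_\varrho=\iint\varrho\,\widetilde\phi\,dpdq,\qquad Q(\phi,\partial_x\Psi_\varrho)=i\iint\Omega\varrho\,\widetilde\phi\,dpdq .
\end{equation}
Moreover,
\begin{equation}\label{orth}
\int\re\rho(\mathbf v)\,\partial_x\Psi_\varrho=0\qquad\text{for all }\mathbf v\in V .
\end{equation}
Indeed, $\partial_x\Psi_\varrho=\cA\Psi_{i\varrho/\Omega}$ by \eqref{sq}. By \eqref{AN}, the integral is therefore unchanged when $(\mathbf v,\varrho)$ is replaced by $(-N\mathbf v,i\varrho/\Omega)$, and $N$ is nilpotent.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Eigenfunctions.} Let $0\ne\phi\in E\otimes\C$ and $\partial_x\cL\phi=\mu\phi$. This means that $Q(\phi,g_x)=-\mu\int\phi g$ for all $g\in\cS$. By \eqref{pack}, $(i\Omega+\mu)\widetilde\phi=0$, so $\widetilde\phi=0$ almost everywhere. Since $\overline{\Psi_{p,q}}=\Psi_{q,p}$, the same holds for $\re\phi$ and $\im\phi$. By Lemma \ref{kerT},
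\[
\phi=\partial_x\re\rho(\mathbf v_1)+i\,\partial_x\re\rho(\mathbf v_2),\qquad\mathbf v_1,\mathbf v_2\in G .
\]
Differentiating the eigenvalue equation, we see that the left hand side of \eqref{lin} equals $-\mu\phi_x$. By \eqref{AN} and Lemma \ref{inj}, $(\mathbf v_1,\mathbf v_2)$ is then an eigenvector, with eigenvalue $-\mu$, of the complexification of the real linear map $N|_G$. Since $N$ is nilpotent, $\mu=0$. This proves (iii).

It also follows that $N\mathbf v_1=N\mathbf v_2=0$. By Lemma \ref{alg}, every element of $\ker Q$ therefore has the form \eqref{dot}.

\emph{Nondegeneracy.} Let $\phi$ solve \eqref{lin} and tend to zero at infinity. Then $u\phi\in L^2$, so the Fourier multiplier $6/\sigma$ maps $u\phi$ to some $\phi_1\in E$. The difference $\phi-\phi_1$ is annihilated by $\partial_x^4-\partial_x^2-\partial_y^2$, whose symbol vanishes only at the origin. So it is a polynomial. It is the sum of a function tending to zero and an $L^2$ function, hence it is zero. Thus $\phi=\phi_1\in\ker Q$, and $\phi$ has the form \eqref{dot}.

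Conversely, the functions \eqref{dot} solve \eqref{lin}, and they tend to zero by Lemma \ref{asym}. By Lemma \ref{inj} they form a space of real dimension $2k$. This proves (i).

\emph{Morse index.} By \eqref{Q}, $Q\ge0$ on the subspace where all the $\re\ell_\nu$ vanish. So the index is at most $k^2$.

If $\phi\in\ker Q$, then $\widetilde\phi=0$ by \eqref{pack}. Proposition \ref{form} then gives $\ell_\nu(\phi)=0$ for all $\nu$. By the Fredholm alternative, there are $\phi_\nu\in E$ with
\[
Q(\phi_\nu,\cdot)=\re\ell_\nu,\qquad1\le\nu\le k^2 .
\]
Testing with $\partial_x\Psi_\varrho$ and using \eqref{pack} and \eqref{orth}, we find $\widetilde{\phi_\nu}=0$. Hence \eqref{Q} reduces to
\[
\re\ell_\nu=-\frac{2\sqrt3}\pi\sum_{\nu'}\big(\re\ell_{\nu'}(\phi_\nu)\,\re\ell_{\nu'}-\im\ell_{\nu'}(\phi_\nu)\,\im\ell_{\nu'}\big).
\]
The functionals are independent, so
\[
Q(\phi_{\nu'},\phi_\nu)=\re\ell_{\nu'}(\phi_\nu)=-\frac\pi{2\sqrt3}\,\delta_{\nu\nu'} .
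\]
Thus $Q$ is negative definite on a subspace of dimension $k^2$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{even}]
The functions $\psi^*(-X,\lambda)$ and $\overline{\psi(x,-y,\bar\lambda)}$ satisfy \eqref{ans}--\eqref{cond} with parameters $-a$ and $\bar a$, respectively. Hence
\[
u_{k,-a}(x,y)=u_{k,a}(-x,-y),\qquad u_{k,\bar a}(x,y)=u_{k,a}(x,-y).
\]
As the parametrization is injective, $u_{k,a}$ is even in both variables exactly when $a=0$. Differentiating the first identity at $a=0$ and using Theorem \ref{main}(i), we see that every element of the kernel at $u_{k,0}$ is odd under $X\mapsto-X$.

By Lemma \ref{asym}, $u_{k,0}\in E$. Recall that $E\subset L^p$ for $2\le p\le6$, see \cite{BS}. So for $\alpha$ near $2$ the map $v\mapsto|v|^\alpha$ is $C^1$ from $E$ to $L^{3/2}\subset E^*$, and it is jointly continuous in $(v,\alpha)$ together with its derivative. At $(u_{k,0},2)$, the linearized equation is Fredholm of index zero and injective on even functions. We apply the implicit function theorem in the even subspace at each of $u_{1,0},\dots,u_{n,0}$.
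\end{proof}

We close with two comments. For $k=1$ and $a=0$, the Wronskian of \eqref{wr} gives $\tau_{1,0}=x^2+y^2+3$, and the last term of \eqref{Q} with $\phi'=\phi$ is
\[
-\frac3{2\pi}\left[\Big(\int\phi\,U\Big)^2-\Big(\int\phi\,\partial_x^{-1}U_y\Big)^2\right].
\]
This recovers the index one of \cite{LW}. Next, Corollary \ref{even} supplies, in every degree, the nondegeneracy required by the construction of Gross--Pitaevskii traveling waves proposed in \cite{LYW2}. We have not carried out that construction here.

\end{document}
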